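# Online Private Query Release over Infinite Universes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study answering counting queries online under differential privacy. The general-purpose algorithms for this problem, including private multiplicative weights and the recent online factorization mechanisms, have error that grows with the size of the data universe. We show that the universe size can be replaced by VC dimension. For every class of finite VC dimension, over any universe, a dataset of size polylogarithmic in $m$ suffices to answer $m$ non-adaptive queries online. For every other class, size $\Omega(\sqrt m)$ is necessary even offline. So the same classes of counting queries are tractable online and offline. This equivalence fails for real-valued queries: we give one class that needs $O(\log^2 m)$ data points offline and $\tilde\Omega(\sqrt m)$ online. Our main tool is an online version of the exponential mechanism, whose range is revealed gradually by the queries.

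## 1 Introduction

Consider an analyst who explores a sensitive dataset of points in $\mathbb R^d$ by asking how many of them lie in various halfspaces. If all $m$ queries are submitted together, it does not matter that $\mathbb R^d$ is infinite. The queries cut the space into $O(m^d)$ regions, and a private algorithm can treat each region as one point. If each query must be answered before the next is revealed, this reduction is unavailable, since any region may be cut again later. Can a private algorithm still answer very many queries? We determine the classes of counting queries for which it can.

### 1.1 Private Query Release

A dataset is a tuple $x\in U^n$, where the universe $U$ is an arbitrary set. Two datasets are neighbors if they differ in one entry. An algorithm $M$ is $(\varepsilon,\delta)$-differentially private [DMNS06] if
$$\Pr[M(x)\in S]\le e^\varepsilon\Pr[M(x')\in S]+\delta$$
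for all neighbors $x,x'$ and all events $S$.

A statistical query is a function $q:U\to[0,1]$, with answer $q(x)=\frac1n\sum_i q(x_i)$. It is a counting query if its values lie in $\{0,1\}$. The analyst asks $m$ queries from a known class $\mathcal Q$. The analyst is *non-adaptive* if the sequence is fixed in advance, although the algorithm sees it one query at a time.

Independent Gaussian noise gives small constant error once $n=\tilde O(\sqrt m)$. The median mechanism [RR10] and private multiplicative weights [HR10] need only $n=\mathrm{poly}(\log m,\log|U|)$. Nikolov, Tang, and Ullman [NTU26] showed that online algorithms can even compete with the best offline factorization mechanism, for non-adaptive analysts. Nikolov and Tang [NT26] extended this to adaptive analysts. Their competitive ratios again grow with $\log|U|$, and [NT26] shows that some such growth is necessary. Apart from Gaussian noise, none of these guarantees applies to an infinite universe.

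Over infinite universes, the entire class can be released privately exactly when its Littlestone dimension is finite [ABLMM22, BLM20]. This excludes even thresholds on the line. Bun, Steinke, and Ullman [BSU17] gave an online algorithm for thresholds with $n$ logarithmic in $m$, which relies on sorting the data. They also showed that online queries can be exponentially harder than offline ones, using classes that grow with $n$. We know of no earlier polylogarithmic bound for general VC classes.

### 1.2 Counting Queries

Our main result holds for every VC class. The dual VC dimension $d^*$ and the hereditary discrepancy $\mathrm{hdisc}$ are recalled in Section 2. A class of VC dimension $d$ always has $d^*<2^{d+1}$, and for halfspaces $d^*=O(d)$.

**Theorem 1.1.** *Let $\mathcal Q$ be a class of counting queries on any universe, with VC dimension at most $d$ and dual VC dimension at most $d^*$, where $d,d^*\ge1$. Let $n,m\ge2$, $\varepsilon\in(0,1]$ and $\delta,\beta\in(0,\frac12]$, and put*
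$$L=d^*\log m+\log\frac n\beta,\qquad \Lambda=\log n\cdot\sqrt{\log\frac1\delta}\cdot\log\frac m{\beta\delta}.$$
*There is an interactive algorithm, $(\varepsilon,\delta)$-differentially private even for adaptive analysts, whose answers to any $m$ non-adaptive queries from $\mathcal Q$ satisfy, with probability at least $1-\beta$,*
$$\max_t|a_t-q_t(x)|=O\left(\sqrt{dL}\,\Big(\frac{\Lambda}{\varepsilon n}\Big)^{1/3}\right).$$
*If $\mathrm{hdisc}(\mathcal Q,w)\le Aw^\kappa$ for all $w$, with $A\ge1$ and $\kappa\in[0,\frac12]$, then the same holds with error*
$$O\left(A\log n\cdot L^{1-\kappa}\Big(\frac{\Lambda}{\varepsilon n}\Big)^{2(1-\kappa)/3}\right).$$

The theorem covers halfspaces, polynomial threshold functions, and ReLU networks of a fixed architecture over $\mathbb R^d$, as well as classes with no geometric structure. If the shatter function is $O(w^p)$ with $p>1$, we may take $\kappa=\frac12-\frac1{2p}$ [Mat95], and the error decays as $n^{-1/3-1/(3p)}$. For $\kappa=0$ it decays as $n^{-2/3}$, the rate that the small-dataset algorithm of [NTU26] obtains for such classes on finite universes.

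Let $n_{\rm on}(\mathcal Q,m,\alpha)$ be the least $n$ for which some $(1,1/m)$-differentially private algorithm answers any $m$ non-adaptive online queries from $\mathcal Q$, all within $\alpha$, with probability $9/10$. Define $n_{\rm off}\le n_{\rm on}$ in the same way for algorithms that see all queries first.

**Corollary 1.2 (Dichotomy).** *Let $\mathcal Q$ be any class of counting queries, and fix $\alpha\in(0,\frac1{10}]$.*

1. *If $\mathcal Q$ has finite VC dimension, then $n_{\rm on}(\mathcal Q,m,\alpha)=O(\log^3m\,\log\log m)$.*
2. *Otherwise $n_{\rm off}(\mathcal Q,m,\alpha)\ge\sqrt m/20$.*

**A Remark on the Parameters.** Theorem 1.1 needs $\delta>0$, since online thresholds require $n=\Omega(m)$ under pure privacy [BSU17]. With $\delta>0$ they still require $n=\Omega(\log m)$ [CLNSS24]. Polynomial dependence on $d^*$ is necessary by Lemma 5.1. Finally, $d$ must refer to the class and not just to the queries asked. Indeed, the hard sequences in [BSU17] induce only $\mathrm{poly}(m)$ patterns on the universe, and any $m$ queries have VC dimension at most $\log_2m$.

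**A Remark on Limitations.** As in the main theorem of [NTU26], we prove accuracy only for non-adaptive analysts. The rate $n^{-1/3}$ falls short of the offline rate $n^{-1/2}$, and we make no claim about running time. We leave the adaptive case and the optimal rate open.

### 1.3 Real-Valued Queries

The first part of Corollary 1.2 extends to real-valued classes of finite pseudo-dimension, because a query is within $\alpha$ of an average of $\lceil1/\alpha\rceil$ of its level sets. One might expect it to extend to every class that is easy offline. It does not.

**Theorem 1.3.** *There is a class $\mathcal Q$ of statistical queries on a countable universe such that $n_{\rm off}(\mathcal Q,m,\alpha)=O(\log^2m)$ for every fixed $\alpha>0$, even with $\delta=0$, while*
$$n_{\rm on}\left(\mathcal Q,m,\tfrac1{10}\right)=\Omega\left(\frac{\sqrt m}{\log m\,\log\log m}\right).$$

For this class, independent noise is optimal online up to logarithmic factors.

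### 1.4 The Online Exponential Mechanism

Theorem 1.1 comes from a general selection algorithm. Let $\mathcal H$ be any set of hypotheses. Let $\ell(h,x)\ge0$ be a loss of sensitivity $1$, meaning that $|\ell(h,x)-\ell(h,x')|\le1$ for neighbors $x,x'$. At time $t$ the analyst presents a *test* $g_t$, which is a function on $\mathcal H$ with finite range. The algorithm should respond with $g_t(h)$ for some $h$ of small loss.

**Theorem 1.4.** *For all $K\ge1$, $m\ge2$, $\varepsilon\in(0,1]$ and $\delta,\beta\in(0,\frac12]$, there is an interactive algorithm, $(\varepsilon,\delta)$-differentially private for adaptive analysts, with the following guarantee. Suppose that $g_1,\dots,g_m$ are non-adaptive, and that $(g_1(h),\dots,g_m(h))$ takes at most $K$ values. Then, with probability at least $1-\beta$, each response equals $g_t(h_t)$ for some $h_t$ with*
$$\ell(h_t,x)\le\inf_h\ell(h,x)+O\left(\frac1\varepsilon\log^{3/2}\frac K\beta\cdot\sqrt{\log\frac1\delta}\cdot\log\frac m{\beta\delta}\right).$$

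Given all the tests in advance, the exponential mechanism [MT07] has excess loss $O(\varepsilon^{-1}\log(K/\beta))$.

**Techniques.** The median mechanism and multiplicative weights pay for privacy whenever a public predictor makes a mistake. Over an infinite universe such a predictor can be wrong at every step, for example during a binary search for a point shared by the whole dataset. We use a different accounting.

The tests seen so far partition $\mathcal H$ into cells. We sample a cell with the exponential mechanism. When a new test splits it, we move to the part of smallest loss. This move is almost free when the best part wins by a clear margin, because neighboring datasets then make the same move. Otherwise we resample. A close contest creates a second part of comparable weight, and so *increases* the normalizing constant of the exponential mechanism. That constant never decreases and stays in $[1,K]$, so about $\log K$ samples suffice.

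For query release, a hypothesis is a sparse approximation of the dataset. Its loss is measured against all queries in the class, including those not yet asked, so a good hypothesis stays good. We build the approximation in levels, each repairing what the previous ones missed. This improves the rate from $n^{-1/4}$ to $n^{-1/3}$.

**Related Work.** The closest result is due to Yan [Yan26], who gave a private predictor for any VC class with sample size polylogarithmic in the number of non-adaptive queries. That algorithm labels contested points at random, which shrinks the set of labelings of the fixed query sequence. Its accuracy is measured on average over a distribution, whereas query release requires every answer to be accurate.

Answering stable queries without paying for them goes back to [BSU17] and [BTT18]. Asi, Feldman, Koren, and Talwar [AFKT23] combine sparse vector tests with resampling by the exponential mechanism, for a fixed finite set of experts. Selecting a sparse approximation is the idea of Blum, Ligett, and Roth [BLR08]. Our multi-level loss is in the spirit of chaining [BBNS19] and of scores based on distance between datasets [AD20, Fit26].

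## 2 Preliminaries

### 2.1 Notation and Set Systems

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. For a finitely supported $\nu:U\to\mathbb R$, let
$$\langle q,\nu\rangle=\sum_uq(u)\nu(u),\qquad \|\nu\|_{\mathcal Q}=\sup_{q\in\mathcal Q}|\langle q,\nu\rangle|\le\|\nu\|_1 .$$
The hereditary discrepancy of a class is
$$\mathrm{hdisc}(\mathcal Q,w)=\max_{S\subseteq U,\ |S|\le w}\ \min_{\chi\in\{\pm1\}^S}\|\chi\|_{\mathcal Q}.$$

The VC dimension $d$ of a class of counting queries is the largest size of a subset of $U$ on which the class realizes all Boolean patterns. The dual VC dimension $d^*$ is the largest number of queries on which the points of $U$ realize all patterns. We use three standard facts.

- $d^*<2^{d+1}$ and $d<2^{d^*+1}$ [Ass83].
- For any $m$ queries, $(q_1(u),\dots,q_m(u))$ takes at most $(m+1)^{d^*}$ values, by the Sauer–Shelah lemma.
- $\mathrm{hdisc}(\mathcal Q,w)\lesssim\sqrt{dw}$, since a random coloring achieves this in expectation [Ver18, Section 8.3].

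### 2.2 Private Interactive Data Analysis

An interactive algorithm receives $q_t$ and outputs $a_t$ before it receives $q_{t+1}$. It is private for adaptive analysts if the transcript is differentially private for every analyst who chooses $q_t$ as a function of $a_1,\dots,a_{t-1}$. Accuracy for non-adaptive analysts must hold for every fixed pair of a dataset and a query sequence. Our lower bounds assume privacy only for fixed sequences.

We use the following tools, all found in [DR14]. Recall that $\Pr[|\mathrm{Lap}(\sigma)|>r]=e^{-r/\sigma}$.

**Lemma 2.1.**

1. *(Exponential mechanism.) If each $\ell(c,\cdot)$ has sensitivity $1$, then sampling $c$ from a finite set with probability proportional to $e^{-\lambda\ell(c,x)}$ is $(2\lambda,0)$-private.*
2. *(AboveThreshold.) Let $f_1,f_2,\dots$ have sensitivity $2$. Let $\zeta\sim\mathrm{Lap}(4/\eta)$ and $\xi_t\sim\mathrm{Lap}(8/\eta)$ be independent. For any $\tau$, the first $t$ with $f_t(x)+\xi_t\le\tau+\zeta$ is $(\eta,0)$-private.*
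3. *(Composition.) For every $\delta'>0$, an adaptive composition of $k$ algorithms that are each $(\eta,0)$-private is $\big(\eta\sqrt{2k\ln(1/\delta')}+k\eta(e^\eta-1),\ \delta'\big)$-private.*
4. *(Offline release [BLR08].) On a universe of size $N$, a $(1,0)$-private algorithm answers $m$ given statistical queries within $\alpha$, with probability $9/10$, from $O(\alpha^{-3}\log N\log m)$ data points.*

## 3 The Online Exponential Mechanism

### 3.1 The Algorithm

Let $\mathcal P_t$ be the partition of $\mathcal H$ according to the value of $(g_1(h),\dots,g_t(h))$, with $\mathcal P_0=\{\mathcal H\}$. It has finitely many nonempty parts, which we call *cells*. The loss of a cell is
$$\ell(c,x)=\inf_{h\in c}\ell(h,x),$$
and it has sensitivity $1$.

The *children* of $c\in\mathcal P_{t-1}$ are the cells of $\mathcal P_t$ contained in $c$. The *best child* is the one of smallest loss, with ties broken by a fixed order. Since there are finitely many children, **the best child has the same loss as its parent**.

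Set
$$R=\Big\lceil24\ln K+8\ln\frac4\beta\Big\rceil,\qquad \eta=\frac{\varepsilon}{4\sqrt{R\ln(2/\delta)}},\qquad b=\frac8\eta\ln\frac{16m}{\beta\delta},\qquad \lambda=\frac1{5b}.\tag{1}$$
Let $\ell_1\le\ell_2$ be the two smallest losses among the children of $c\in\mathcal P_{t-1}$, with $\ell_2=\infty$ if there is only one child. Define
$$\mathrm{gap}_t(c,x)=\min\{\ell_2-\ell_1,\ 6b\}.$$
This function has sensitivity $2$.

> **Algorithm 1.** Draw independent $\xi_t\sim\mathrm{Lap}(8/\eta)$ and $\zeta_t\sim\mathrm{Lap}(4/\eta)$ for $t=1,\dots,m$. Maintain a current cell $c$ and a threshold $\hat\tau$. On receiving $g_t$:
>
> 1. If $t>1$ and $\mathrm{gap}_t(c,x)+\xi_t>\hat\tau$, replace $c$ by its best child. We say that the check passes.
> 2. Otherwise, start a new *epoch*. Sample $c\in\mathcal P_t$ with probability proportional to $e^{-\lambda\ell(c,x)}$, and set $\hat\tau=3b+\zeta_t$. If this would be epoch $R+1$, abort instead.
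> 3. Output the value of $g_t$ on $c$.

Let $\mathcal N$ be the event that all $2m$ Laplace variables have absolute value at most $b$. Then
$$\Pr[\mathcal N]\ge1-2me^{-b\eta/8}=1-\beta\delta/8.$$
On $\mathcal N$,
$$\text{a check passes only if the gap exceeds } b>2,\ \text{ and fails only if the gap is at most }5b.\tag{2}$$

### 3.2 Privacy

**Lemma 3.1.** *Algorithm 1 is $(\varepsilon,\delta)$-differentially private for adaptive analysts.*

*Proof.* Fix neighbors $x,x'$ and an analyst, who may be assumed deterministic. Call a step *disputed* if the current cell has different best children under the two datasets, say $c_1$ under $x$ and $c_2$ under $x'$. At such a step,
$$\ell(c_2,x)\le\ell(c_2,x')+1\le\ell(c_1,x')+1\le\ell(c_1,x)+2.$$
So the gap is at most $2$ under $x$, and by symmetry also under $x'$.

Consider a modified algorithm, defined on the two inputs $x$ and $x'$, whose check always fails at a disputed step. By (2), it behaves exactly like Algorithm 1 on $\mathcal N$.

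Each epoch of the modified algorithm consists of two private steps. The first samples a cell, and is $(\eta,0)$-private since $2\lambda\le\eta$. For the second, condition on the history and on the sampled cell. As long as the checks pass, the cells visited, the responses, and the analyst's tests form one deterministic sequence, common to $x$ and $x'$. This sequence ends at the first disputed step or at time $m$. The rest of the epoch is determined by the first failed check along it, which is $(\eta,0)$-private by Lemma 2.1(2).

There are at most $2R$ such steps. Composing them with $\delta'=\delta/2$ gives privacy parameter at most
$$2\eta\sqrt{R\ln(2/\delta)}+4R\eta^2\le\varepsilon.$$
So the modified algorithm is $(\varepsilon,\delta/2)$-private for the pair $x,x'$. Returning to Algorithm 1 adds at most $(1+e^\varepsilon)\Pr[\neg\mathcal N]\le\delta/2$ to the second parameter. ∎

### 3.3 The Number of Epochs

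**Lemma 3.2.** *If the tests are non-adaptive and $|\mathcal P_m|\le K$, then Algorithm 1 aborts with probability at most $\beta/2$.*

*Proof.* Fix $x$ and the tests, so that all the partitions are fixed. Put
$$w(c)=e^{-\lambda(\ell(c,x)-\ell(\mathcal H,x))},\qquad Z_t=\sum_{c\in\mathcal P_t}w(c).$$
A best child has the same weight as its parent, and all weights are at most $1$. Hence
$$1=Z_0\le Z_1\le\dots\le Z_m\le K.$$

Call $c\in\mathcal P_{t-1}$ *contested at time $t$* if $\mathrm{gap}_t(c,x)\le5b$. Its second-best child then has weight at least $w(c)e^{-5b\lambda}=w(c)/e$. Therefore
$$Z_t-Z_{t-1}\ge\frac1e\sum_{c\text{ contested at time }t}w(c).\tag{3}$$

The *lineage* of $c\in\mathcal P_r$ consists of $c$, its best child, the best child of that cell, and so on. Weight is constant along a lineage, and distinct cells of $\mathcal P_r$ have disjoint lineages. Summing (3) shows that the cells of $\mathcal P_r$ whose lineage is contested at some time in $(r,t]$ have total weight at most $e(Z_t-Z_r)$.

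Let $t(r)$ be the last time $t\le m$ with $Z_t\le(1+\frac1{2e})Z_r$. Call an epoch that starts at time $r$ *lucky* if the lineage of its sampled cell is not contested in $(r,t(r)]$. The sample has distribution $w/Z_r$, so, conditioned on the past, the epoch is unlucky with probability at most
$$e\,(Z_{t(r)}-Z_r)/Z_r\le\tfrac12.$$
Declare epochs that never start to be lucky. The number of lucky epochs among the first $R$ then dominates a $\mathrm{Binomial}(R,\frac12)$ variable. By Hoeffding's inequality, it exceeds $R/4$ except with probability $e^{-R/8}\le\beta/4$.

Now suppose that $\mathcal N$ holds and the algorithm aborts, so that all $R$ epochs end in a failed check. By (2), a lucky epoch starting at time $r$ ends after time $t(r)$. It therefore multiplies $Z$ by more than $1+\frac1{2e}>e^{1/6}$. Hence at most $6\ln K\le R/4$ epochs are lucky. The probability of aborting is thus at most $\beta\delta/8+\beta/4\le\beta/2$. ∎

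*Proof of Theorem 1.4.* Privacy is Lemma 3.1. Since $Z_t\ge1$, a sampled cell has loss above
$$\ell(\mathcal H,x)+\lambda^{-1}\ln(2RK/\beta)$$
with probability at most $\beta/(2R)$. With probability at least $1-\beta$, none of the at most $R$ samples does, and the algorithm does not abort. The loss of the current cell is constant within an epoch, and the cell contains a hypothesis whose loss is within $1$ of it. Substituting (1) gives the bound. ∎

## 4 Application: Online Query Release for VC Classes

In this section we prove Theorem 1.1. Assume that $\mathrm{hdisc}(\mathcal Q,w)\le Aw^\kappa$ for all $w$, with $A\ge1$ and $0\le\kappa\le\frac12$. The first bound of the theorem is the case $A=O(\sqrt d)$, $\kappa=\frac12$.

### 4.1 Sparse Approximations

The next lemma is the rounding argument of Lovász, Spencer, and Vesztergombi [LSV86], keeping track of the total mass.

**Lemma 4.1.** *Let $k\ge1$, and let $\nu$ be finitely supported with $\|\nu\|_1\le k$. There is an integer-valued $y$ with $\|y\|_1\le k$ and $\|\nu-y\|_{\mathcal Q}\le6Ak^\kappa$.*

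*Proof.* Suppose first that $\nu\ge0$. Round every entry down to a multiple of $2^{-B}$, with $B$ large enough that the total loss is at most $\frac12$. Then do the following for $i=B,\dots,1$.

Let $S$ be the set on which the current vector is an odd multiple of $2^{-i}$, so that $|S|\le2^ik$. Choose $\chi\in\{\pm1\}^S$ with $\|\chi\|_{\mathcal Q}\le A(2^ik)^\kappa$, negated if necessary so that its entries sum to at most $0$. Add $2^{-i}\chi$ to the vector. The result is nonnegative, its entries are multiples of $2^{-i+1}$, and its mass has not increased.

The final vector is integral, and the total error is at most
$$\frac12+Ak^\kappa\sum_{i\ge1}2^{-i/2}\le3Ak^\kappa.$$
For general $\nu$, round the positive and negative parts separately. ∎

### 4.2 Hypotheses, Loss, and Tests

Let $s=2^J$ be a parameter chosen below. Let $z_x$ be the histogram of $x$ scaled to total mass $s$, so that $q(x)=\langle q,z_x\rangle/s$. For $j=0,\dots,J$, set
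$$s_j=2^{-j}s,\qquad T_j=6A\sum_{i=0}^js_i^\kappa,\qquad \mathcal H_j=\{y:U\to\mathbb Z\ :\ \|y\|_1\le s_j\},$$
and let $T_{-1}=0$.

A hypothesis is a tuple $y=(y_0,\dots,y_J)\in\mathcal H=\mathcal H_0\times\dots\times\mathcal H_J$. Its *defect* at level $j$ is the least mass that must be added or removed to make its $j$-th partial sum accurate:
$$D_j(y,x)=\inf\big\{\|\nu\|_1:\ \|z_x-y_0-\dots-y_j-\nu\|_{\mathcal Q}\le T_j\big\}.$$
Here $\nu$ ranges over finitely supported real vectors. Let $D=\sum_jD_j$.

Neighbors satisfy $\|z_x-z_{x'}\|_1\le2s/n$, and this difference can be absorbed into $\nu$. Hence the loss
$$\ell(y,x)=\frac{n}{2(J+1)s}\,D(y,x)$$
has sensitivity $1$.

On query $q_t$ we give Algorithm 1 the test
$$g_t(y)=\big(\langle q_t,y_0\rangle,\dots,\langle q_t,y_J\rangle\big).$$
Our answer $a_t$ is the sum of the entries of its response, divided by $s$. Privacy follows from Lemma 3.1.

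The tests reveal each component separately, so every cell is a product $c=c_0\times\dots\times c_J$. Let $N=(m+1)^{d^*}$. An element of $\mathcal H_j$ is a sum of $s_j$ terms, each of which is zero or a signed point. The points of $U$ show at most $N$ patterns on the queries, so there are at most $(2N+1)^{s_j}$ possibilities for $c_j$. Consequently,
$$\text{there are at most }(2N+1)^{2s_j}\text{ possibilities for }(c_j,\dots,c_J).\tag{4}$$
We run Algorithm 1 with $K=(2N+1)^{2s}$.

### 4.3 Accuracy

Fix $x$ and the queries, and drop $x$ from the notation. Write $D(c)=\inf_{y\in c}D(y)$. Algorithm 1 samples a cell with probability proportional to $e^{-\theta D(c)}$, where
$$\theta=\frac{\lambda n}{2(J+1)s}.$$

For $c\in\mathcal P_t$, let $D^{(j)}(c)$ be the minimum of $D(c')$ over the cells $c'\in\mathcal P_t$ whose first $j$ factors are $c_0,\dots,c_{j-1}$. Call $c$ *good* if
$$D(c)\le D^{(j)}(c)+s_j/4\qquad\text{for all }j=0,\dots,J.$$

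**Lemma 4.2.** *Suppose that*
$$\theta\ge8\ln(2N+1)+4\ln\frac{2R(J+1)}\beta.\tag{5}$$
*Then, with probability at least $1-\beta/2$, every sampled cell is good.*

*Proof.* Consider one sample and one level $j$. Condition on the past and on $c_0,\dots,c_{j-1}$. By (4) and (5), the inequality for level $j$ fails with probability at most
$$(2N+1)^{2s_j}e^{-\theta s_j/4}\le\Big(\frac\beta{2R(J+1)}\Big)^{s_j}\le\frac\beta{2R(J+1)}.$$
Take a union bound over the levels and the samples. ∎

**Lemma 4.3.** *If $c$ is good and $y\in c$ satisfies $D(y)<D(c)+\frac14$, then $\|z_x-\sum_jy_j\|_{\mathcal Q}\le T_J+1$.*

*Proof.* We show by induction on $j$ that $D_j(y)<s_j/2$. There is a vector $\nu$ with
$$\|\nu\|_1\le s_j\qquad\text{and}\qquad\|z_x-y_0-\dots-y_{j-1}-\nu\|_{\mathcal Q}\le T_{j-1}.$$
For $j=0$, take $\nu=z_x$. For $j\ge1$, such a vector exists because $D_{j-1}(y)<s_{j-1}/2=s_j$.

Round $\nu$ to $y'_j\in\mathcal H_j$ by Lemma 4.1, and let
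$$y'=(y_0,\dots,y_{j-1},y'_j,0,\dots,0).$$
Then $D_i(y')=D_i(y)$ for $i<j$, and $D_i(y')=0$ for $i\ge j$. The cell containing $y'$ has the same first $j$ factors as $c$, so $D^{(j)}(c)\le\sum_{i<j}D_i(y)$. Since $c$ is good,
$$\sum_{i\le j}D_i(y)\le D(y)<D(c)+\frac14\le\sum_{i<j}D_i(y)+\frac{s_j}4+\frac14 .$$
As $s_j\ge1$, this gives $D_j(y)<s_j/2$ and completes the induction.

At $j=J$ we obtain $D_J(y)<\frac12$. The lemma follows because $\|\nu\|_{\mathcal Q}\le\|\nu\|_1$. ∎

*Proof of Theorem 1.1.* For a large absolute constant $C$, let $s$ be the largest power of two with
$$C(sL)^{3/2}\Lambda\le\varepsilon n.$$
If no $s\ge1$ qualifies, both claimed bounds are at least a positive constant, and we may answer $0$ throughout.

Otherwise $s\le n$ and $s\gtrsim(\varepsilon n/\Lambda)^{2/3}/L$. By (1), $R\lesssim sL$, so the right side of (5) is $O(L)$. Also $J+1\lesssim\log n$, and therefore
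$$\theta\gtrsim\frac{\varepsilon n}{s^{3/2}\sqrt L\,\Lambda}\ge CL.$$
The implied constants in these estimates for (5) do not depend on $C$. So (5) holds when $C$ is large enough.

By Lemmas 3.2 and 4.2, with probability at least $1-\beta$ the algorithm does not abort and samples only good cells. At any time, the current cell is a subset of the last sampled cell $c$ and has the same loss. It therefore contains some $y$ with $D(y)<D(c)+\frac14$. The answer is $a_t=\langle q_t,\sum_jy_j\rangle/s$, so Lemma 4.3 gives
$$|a_t-q_t(x)|\le\frac{T_J+1}s.$$
We always have $T_J\le6A(J+1)s^\kappa$, and for $\kappa=\frac12$ the geometric sum gives $T_J\lesssim A\sqrt s$. Substituting the value of $s$ proves both bounds. ∎

## 5 Lower Bounds

### 5.1 A Fingerprinting Lemma

Both lower bounds follow from one lemma. Its proof uses the fingerprinting statistic of Tardos [Tar08], which was brought to privacy in [BUV14]. As in [BSU17], information about each column becomes public only after that column has been answered.

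Fix an integer $G\ge1$. A dataset is a matrix $X\in\{0,\dots,G\}^{n\times m}$ with one row per individual. It *fits* a sequence $j\in\{0,\dots,G-1\}^m$ if $X_{it}\in\{j_t,j_t+1\}$ for all $i$ and $t$.

**Lemma 5.1.** *Consider an algorithm that holds $X$ and outputs $a_t$ after being told only $j_1,\dots,j_{t-1}$. Suppose that it is $(1,1/m)$-differentially private for each fixed $j$. Suppose also that, whenever $X$ fits $j$, with probability at least $9/10$ we have $|a_t-\frac1{nG}\sum_iX_{it}|\le\frac1{10}$ for all $t$. Then $n\ge\sqrt m/(20G)$.*

*Proof.* We may clip the answers to $[0,1]$. Independently for each $t$, draw $j_t$ uniformly, and draw $p_t\in(0,1)$ with density $1/(\pi\sqrt{p(1-p)})$. Let $X_{it}=j_t+B_{it}$, where the $B_{it}\sim\mathrm{Bernoulli}(p_t)$ are independent. Define
$$\sigma_{it}=\frac{B_{it}-p_t}{\sqrt{p_t(1-p_t)}},\qquad W_i=\sum_ta_t\sigma_{it}.$$

*Accuracy makes the $W_i$ large.* Let $f_k(p)=\mathbb E[a_t\mid j_t=k,\ p_t=p]$, which is a polynomial in $p$. The answer $a_t$ depends on $(j_t,p_t)$ only through column $t$, so $f_k(1)=f_{k+1}(0)$. Accuracy gives $f_0(0)\le\frac15$ and $f_{G-1}(1)\ge\frac45$. Differentiating the product measure gives
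$$\mathbb E\Big[a_t\sum_i\sigma_{it}\ \Big|\ j_t=k,\ p_t=p\Big]=\sqrt{p(1-p)}\,f_k'(p).$$
Averaging over $p$ and $k$, the terms telescope:
$$\mathbb E\Big[a_t\sum_i\sigma_{it}\Big]=\frac1{\pi G}\sum_{k=0}^{G-1}\big(f_k(1)-f_k(0)\big)\ge\frac3{5\pi G}.$$
Hence $\sum_i\mathbb EW_i\ge3m/(5\pi G)$.

*Privacy makes them small.* Let $a'$ be the answers when row $i$ is replaced by an independent copy given $(j,p)$, and let $W_i'=\sum_ta'_t\sigma_{it}$. Given $(j,p)$, the variables $\sigma_{i1},\dots,\sigma_{im}$ are independent of each other and of $a'$, with mean $0$ and variance $1$. So $\mathbb E(W_i')^2\le m$. By Cauchy–Schwarz, $\mathbb EW_i^2\le m^2$.

Privacy gives $\Pr[W_i>r]\le e\Pr[W_i'>r]+1/m$ for every $r$. Using $(W-M)_+\le W^2/(4M)$ with $M=m^{3/2}/2$, we get
$$\mathbb EW_i\le\int_0^M\Pr[W_i>r]\,dr+\frac{m^2}{4M}\le e\sqrt m+\frac Mm+\frac{m^2}{4M}=(e+1)\sqrt m.$$
Combining the two bounds gives $n\ge3\sqrt m/(5\pi(e+1)G)\ge\sqrt m/(20G)$. ∎

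*Proof of Corollary 1.2.* Part 1 is Theorem 1.1 with $\varepsilon=1$, $\delta=1/m$ and $\beta=1/10$.

For part 2, the dual VC dimension is also infinite, so there are $m$ queries on which $U$ realizes every pattern in $\{0,1\}^m$. Choose one point for each pattern. An offline algorithm for these queries then satisfies the hypotheses of Lemma 5.1 with $G=1$, where $j$ is identically zero. ∎

### 5.2 Separating Online and Offline Real-Valued Queries

For $k\ge1$, let
$$G_k=k2^k,\qquad M_k=2^{2^k},\qquad U_k=\{0,\dots,G_k\}^{M_k},$$
and let $U$ be the disjoint union of the $U_k$. For $u\in U_k$ and a string $v\in\{0,\dots,G_k\}^l$ with $0\le l<M_k$, put
$$\rho(u,v)=\max\{1,\ |u_1-v_1|,\dots,|u_l-v_l|\},$$
$$q_{k,v}(u)=\frac{u_{l+1}}{G_k}\cdot\max\Big\{0,\ 1-\frac{\log_2\rho(u,v)}k\Big\}.$$
Set $q_{k,v}=0$ outside $U_k$, and let $\mathcal Q$ consist of all the $q_{k,v}$. We call $l$ the length of the query.

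A query reads the next coordinate of the points whose prefix is close to $v$. Closeness is measured on a logarithmic scale, so distances matter only approximately. This is what makes the class easy offline.

*Proof of Theorem 1.3.* **Online lower bound.** Let $k$ be least with $M_k\ge m$, so that $G_k=O(\log m\log\log m)$. In the setting of Lemma 5.1 with $G=G_k$, pad the rows of $X$ with zeros to make them points of $U_k$. At time $t$, ask $q_{k,v}$ for $v=(j_1,\dots,j_{t-1})$. If $X$ fits $j$, then $\rho=1$ for every row, and the true answer is $\frac1{nG}\sum_iX_{it}$. The lemma gives $n_{\rm on}\ge\sqrt m/(20G_k)$.

**Offline upper bound.** Fix $m$ queries, and let $B=\lceil10/\alpha\rceil$. We assign a *signature* to each $u\in U_k$ with $k\ge B$. For $i=1,\dots,B$, let $w^i$ be a longest asked query $q_{k,v}$ with $\rho(u,v)\le2^{ik/B}$, or $\bot$ if there is none. The signature records $w^1,\dots,w^B$. If $w^B\ne\bot$ has length $l$, it also records $\lfloor Bu_{l+1}/G_k\rfloor$. Over all $k\ge B$, there are at most $(m+1)^B(B+2)$ signatures.

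We claim that two points $u,u'$ with the same signature differ by at most $5/B$ on every asked query. If $w^B=\bot$, all asked queries vanish on both points. Otherwise both lie in the same $U_k$. Take an asked query $q_{k,v}$ of length $l$, and assume without loss of generality that
$$r:=\rho(u,v)\le\rho(u',v)=:r'.$$
If $r>2^k$, the query vanishes on both points. So assume $r\le2^k$, and compare the two factors in the definition of $q_{k,v}$.

- *First factor.* The query $w^B$ has length at least $l$. If its length is exactly $l$, the signature shows that the first factors differ by at most $1/B$. If it is longer, then $u_{l+1}$ and $u'_{l+1}$ are within $2^k$ of the same number, and the first factors differ by at most $2/k\le2/B$.
- *Second factor.* Let $i\ge1$ be least with $r\le2^{ik/B}$, so that $2^{ik/B}\le2^{k/B}r$. The query $w^i$ has length at least $l$, and both points are within $2^{ik/B}$ of its string on the first $l$ coordinates. Thus
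$$r'\le r+2\cdot2^{ik/B}\le3\cdot2^{k/B}r.$$
The second factors therefore differ by at most $1/B+(\log_23)/k\le3/B$.

Both factors lie in $[0,1]$, so the claim follows.

Now replace each data point by a fixed representative of its signature, leaving the finitely many points of $\bigcup_{k<B}U_k$ unchanged. This map preserves neighboring datasets and changes each answer by at most $5/B\le\alpha/2$. For fixed $\alpha$, the resulting universe has size $m^{O(1)}$. Lemma 2.1(4), applied with accuracy $\alpha/2$, gives $n_{\rm off}=O(\log^2m)$ under pure differential privacy. ∎
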